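# The Sard Conjecture Is Generically False: Abnormal Extremals of Endpoints-Constrained Control Problems on Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study driftless control systems on a manifold, with both endpoints prescribed. Let the number of inputs be odd and at least three, and let the dimension be large. We prove that, for an open and dense set of systems, the abnormal trajectories issuing from a given point reach a set with nonempty interior. Hence the Sard conjecture fails for generic systems. As an application, there is an open set of endpoints-constrained problems, each of which has an admissible control satisfying the maximum principle and the second order necessary condition of integral form for every cost.

**MSC (2020)** 49K15, 53C17, 58K05, 93B27, 37C29

## 1. Introduction

Let $M$ be a smooth $n$-dimensional Riemannian manifold with Levi-Civita connection $\nabla$, and let $f=(f_1,\dots,f_m)$ be smooth vector fields on $M$. Fix $T>0$, points $a,b\in M$, a smooth running cost $f^0$, and a set $U\subset\mathbb R^m$ with $0$ in its interior. Consider the problem

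**(P)** Minimize $\int_0^Tf^0(t,q(t),u(t))\,dt$ over bounded measurable $u:[0,T]\to U$, subject to
$$\dot q=\sum_{i=1}^m u_if_i(q),\qquad q(0)=a,\quad q(T)=b. \tag{1.1}$$

A control is *abnormal* if it is a critical point of the endpoint map $u\mapsto q(T)$. It then satisfies Pontryagin's maximum principle whatever the cost is.

Abnormal controls are a basic obstacle in the second order theory. Deng and Zhang [8] obtained second order necessary conditions for endpoints-constrained problems on Riemannian manifolds, with a general control set. Their quasi-pointwise conditions assume a unique, normal multiplier. Their integral condition does not, but every abnormal control of (P) satisfies it automatically (see Section 3.1). In nonlinear programming, Sard's theorem removes this difficulty: for almost every value of the constraints, no feasible point is abnormal [18]. One would like to know *whether the same is true in optimal control, at least for a generic system.*

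For a fixed bracket generating system, this is the Sard conjecture: the abnormal trajectories issuing from a point should reach a null set ([16], [1, Problem III]). It was proved in dimension three for generic distributions by Zelenko and Zhitomirskii [20], and for analytic ones by Belotto da Silva, Figalli, Parusiński and Rifford [3]. It also holds in several classes of Carnot groups [13, 14]. In 2026, Lerario, Rizzi and Tiberio [15] constructed an endpoint map without regular values, and Wang and Zelenko [19] gave an equiregular counterexample.

For generic systems the known results point in the positive direction. Chitour, Jean and Trélat [6] showed that all nontrivial abnormal trajectories have corank one and minimal order. Belotto da Silva, Parusiński and Rifford [4] proved the conjecture for generic distributions of corank one. To our knowledge, no counterexample was known to survive arbitrary small perturbations.

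We show that, for odd $m\ge3$ and large $n$, it is the *failure* of the conjecture that is generic.

There are two difficulties. First, the abnormal extremals of a generic system solve an ordinary differential equation, and the endpoints of a smooth finite dimensional family of them form a null set. We get around this by using zeros of the equation that are reached in finite length. An extremal can enter such a zero along a two dimensional separatrix and leave along another orbit of the same separatrix. This gives a stable branching, and hence a group of return maps. Second, discrete choices must fill an open set within finite length. We repeat the branching at all small scales, and use the fact that the jets of the return maps along closed loops generate a nilpotent group.

Several ideas come from elsewhere. Transversal connections between zeros of a divergence free field are the "separators" of magnetic topology [12]. Our return maps are analogues of scattering maps [7]. The covering argument is in the spirit of blenders [5], and filling an interval by infinitely many discrete choices goes back to Kupka's counterexample to the Morse–Sard theorem [11].

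Section 2 states the main results. Section 3 applies them to Problem (P) and presents the example on which the construction is built. The proofs are in Section 4, and Section 5 collects three standard facts.

## 2. Statement of the main results

### 2.1. Notations and assumptions

Let $\mathcal F$ be the space of $m$-tuples of smooth vector fields on $M$. It carries either the compact-open or the Whitney $C^\infty$ topology; all statements hold for both. Throughout, **$m$ is odd and $m\ge3$**.

**Definition 2.1.** A solution $q(\cdot)$ of the equation in (1.1) is *abnormal* if there is a nowhere vanishing Lipschitz covector field $\lambda(\cdot)$ along it such that
$$\nabla_{\dot q}\lambda=-\sum_i u_i\nabla f_i(\lambda,\cdot),\qquad \lambda(f_1)=\dots=\lambda(f_m)=0. \tag{2.1}$$
For $\delta>0$, we denote by $\mathrm{Abn}_\delta(a)$ the set of endpoints $q(T)$ of abnormal trajectories with $q(0)=a$ and $\|u\|_\infty\le\delta$.

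Condition (2.1) is the usual description of the critical points of the endpoint map [16]. It does not depend on the metric. Where the $f_i$ are independent, it depends only on their span.

### 2.2. Generic failure of the Sard property

**Theorem 2.1.** *There is $n_0=n_0(m)$ such that, if $n\ge n_0$ and $q_0\in M$, there is an open and dense set $\mathcal O(q_0)\subset\mathcal F$ with the following property. Let $f\in\mathcal O(q_0)$, let $\delta>0$, and let $M'$ be a neighborhood of $q_0$. Then there is a nonempty open set $O\subset M'$ such that any two points of $O\cup\{q_0\}$ are joined in $M'$ by an abnormal trajectory with $\|u\|_\infty\le\delta$.*

*In particular, $\mathrm{Abn}_\delta(q_0)$ has nonempty interior for every $\delta>0$.*

**Theorem 2.2.** *Let $n\ge n_0$. For every $f$ in a residual subset of $\mathcal F$ and every $\delta>0$, there is an open and dense set $M_\delta\subset M$ such that $\mathrm{Abn}_\delta(q)$ is a neighborhood of $q$ for all $q\in M_\delta$.*

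Thus, at each point of the residual set $\bigcap_jM_{1/j}$, a generic system is locally controllable by arbitrarily small abnormal controls.

**Remark 2.1.** All perturbations in the proof are supported near $q_0$, so Theorem 2.1 also holds for distributions of rank $m$. The systems that are bracket generating and equiregular near $q_0$ contain an open dense set, so these properties may be imposed as well. On $\mathbb R^n$ the set $\mathcal O(q_0)$ contains polynomial systems, since it is open in the compact-open topology.

**Remark 2.2.** We obtain $n_0=1+\dim\mathfrak f$, where $\mathfrak f$ is the free nilpotent Lie algebra with $m$ generators and step $k$. Here $k$ is an absolute constant, which we do not compute. Some restriction on $n$ is necessary by [4]. The case of even $m$ is not settled here.

## 3. Applications

### 3.1. Problems with endpoints constraints

**Corollary 3.1.** *Let $n\ge n_0$. Every neighborhood of a point $(f,q_0,q_0)\in\mathcal F\times M\times M$ contains a nonempty open set of data $(\tilde f,a,b)$ for which Problem (P) has an abnormal admissible control. For every cost, this control satisfies the conclusions of the maximum principle and of the second order necessary condition [8, Theorems 3.1 and 3.2].*

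*Proof.* Take an open neighborhood $\mathcal W$ of $f$, a compact neighborhood $M'$ of $q_0$, and $\delta>0$ with $\{|u|\le\delta\}\subset U$. For $O$ in a countable base of nonempty open subsets of the interior of $M'$, let $\mathcal F_O$ be the set of systems for which any two points of $O$ are joined in $M'$ by an abnormal trajectory with $\|u\|_\infty\le\delta$.

Each $\mathcal F_O$ is closed. Indeed, normalize $|\lambda(0)|=1$. Along a subsequence the controls converge weakly-$*$ and the pairs $(q,\lambda)$ converge uniformly, so (1.1) and (2.1) pass to the limit. By Theorem 2.1 the sets $\mathcal F_O$ cover $\mathcal W\cap\mathcal O(q_0)$. By Baire's theorem, one of them contains a nonempty open set $\mathcal W'\subset\mathcal W$. The required set of data is $\mathcal W'\times O\times O$.

Now take the cost multiplier equal to zero. By (2.1), the Hamiltonian along $\lambda$ vanishes for all control values. Hence both $\lambda$ and $-\lambda$ satisfy the maximum principle. The second order inequality of [8] is linear in the multiplier, so for each critical direction it holds for one of the two. $\square$

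**Remark 3.1.** We do not claim that these controls are optimal. Second order conditions of index type, in which one multiplier serves all directions, lead to the Goh condition $\lambda([f_i,f_j])=0$ [2]. For a generic distribution of rank at least three, no nontrivial abnormal extremal satisfies it [6]. So such conditions generically eliminate the abnormal extremals, whereas perturbing the system and the endpoints alone does not.

### 3.2. An example

On $\mathbb R^3$, with the sum taken over the cyclic permutations $(i,j,l)$ of $(1,2,3)$, put
$$\alpha^*=\sum(\cos x_l-\cos x_j)\sin x_j\sin x_l\,dx_i,\qquad \beta=x_1\,dx_2 .$$
A trajectory of the system $\dot x=u$, $\dot z=\alpha^*(u)$ is abnormal exactly when $\dot x\times B^*(x)=0$, where $B^*=\operatorname{curl}\alpha^*$. One computes
$$B^*_i=\sin x_i\,\big[\cos2x_j+\cos2x_l-\cos x_i(\cos x_j+\cos x_l)\big].$$
The planes $x_i\in\pi\mathbb Z$ are invariant under $B^*$. Let $\Gamma$ be the hexagon
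$$o=(0,0,\pi)\to(\pi,0,\pi)\to(\pi,0,0)\to(\pi,\pi,0)\to(0,\pi,0)\to(0,\pi,\pi)\to o.$$
Its vertices are zeros of $B^*$, of two alternating types.

* If exactly one coordinate $x_i$ equals $\pi$, the eigenvalues are $2,2,-4$. The unstable manifold is open in the plane $x_i=\pi$.
* If exactly one coordinate $x_i$ equals $0$, the eigenvalues are $-2,-2,4$. The stable manifold is open in the plane $x_i=0$.

On a side parallel to the $i$-th axis, $B^*=2\sin x_i\,\partial_i$. Thus each side is an orbit along which a two dimensional unstable manifold meets a two dimensional stable manifold transversally. Moreover,
$$\int_\Gamma\alpha^*=0,\qquad\int_\Gamma\beta=\pi^2. \tag{3.1}$$
The rotation $R=\operatorname{diag}(-1,-1,1)$ preserves $\alpha^*$ and $\beta$ and fixes $o$. So $R\Gamma$ is a second such hexagon through $o$. An abnormal trajectory can run through the two hexagons in any order and in either direction.

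## 4. Proof of the main results

We first prove two general lemmas. We then turn the example into a homogeneous model, show that this model is a scaling limit of every generic system, and deduce the theorems.

### 4.1. Some lemmas

Use coordinates $q=(\xi,v)\in\mathbb R^m\times\mathbb R^{n-m}$ in which the span of the $f_i$ is given by $dv=A(q)\,d\xi$. Write $\xi=(x,x',x'')$, with $x\in\mathbb R^3$ and $x',x''\in\mathbb R^{(m-3)/2}$. On the space of pairs $(q,p)$ with $p\in\mathbb R^{n-m}\setminus\{0\}$, put
$$\Theta=p\cdot(dv-A\,d\xi).$$
A Lipschitz curve $\gamma$ is a *characteristic* if $d\Theta(\dot\gamma,\cdot)=0$ almost everywhere. Evaluation on $\partial_p$ gives $\dot v=A\dot\xi$, so $\Theta(\dot\gamma)=0$. Evaluation on $\partial_v$ and $\partial_\xi$ gives (2.1) for $\lambda=p\cdot(dv-A\,d\xi)$. Hence characteristics project to abnormal trajectories, as observed by Hsu [10]. Characteristics may be reversed, reparametrized and concatenated, and $p$ may be multiplied by a nonzero constant.

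Suppose that $d\Theta$ is nondegenerate on the level sets of $x$. Let $V_1,V_2,V_3$ be the fields that are $d\Theta$-orthogonal to these level sets and satisfy $V_ix_j=\delta_{ij}$. Put
$$B_i=-d\Theta(V_j,V_l)\ \text{ for cyclic }(i,j,l),\qquad Z=\sum_{i=1}^3B_iV_i,\qquad\Sigma=\{B=0\}. \tag{4.1}$$
Then $d\Theta(Z,\cdot)=0$, so the orbits of $Z$ are characteristics.

The following terms apply to any field $Z=\sum_{i=1}^3B_iV_i$ with independent $V_i$.

* A zero $\sigma$ is *emitting* if the matrix $(V_jB_i(\sigma))$ has two eigenvalues with positive real part and one with negative real part. It is *absorbing* if the signs are opposite. Near such a zero, $\Sigma$ has codimension three.
* $W(\sigma)$ denotes the two dimensional unstable, respectively stable, manifold of $\sigma$. By Lemma 5.1, the manifolds $W(\tilde\sigma)$ with $\tilde\sigma\in\Sigma$ near $\sigma$ foliate a hypersurface $\mathbf W(\sigma)$.
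* An *edge* is an orbit from an emitting zero $\sigma^-$ to an absorbing zero $\sigma^+$, along which $W(\sigma^-)$ is transversal to $\mathbf W(\sigma^+)$ and $W(\sigma^+)$ is transversal to $\mathbf W(\sigma^-)$.
* A *chain* is a finite concatenation of edges, each traversed in either direction.

**Lemma 4.1.** *A chain starting at $\sigma$ continues uniquely to a nearby chain starting at any nearby zero. The map from initial to final points is a local diffeomorphism of $\Sigma$, called the holonomy of the chain. These chains have locally bounded length and persist under perturbation. The holonomy, and the integrals of smooth forms along the chains, depend smoothly on parameters and continuously on $(B_i,V_i)$ in the $C^\infty$ topology.*

*Suppose that $Z_\tau$ is given by (4.1) for a family $\Theta_\tau$, and that $\gamma_\tau$ is a smooth family of chains from $\sigma_\tau$ to $\sigma'_\tau$. Then, at $\tau=0$,*
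$$\Theta_0(\partial_\tau\sigma'_\tau)-\Theta_0(\partial_\tau\sigma_\tau)=-\int_{\gamma_0}\partial_\tau\Theta_\tau. \tag{4.2}$$
*In particular, holonomies preserve $\Theta|_\Sigma$.*

*Proof.* It suffices to treat one edge. In a cross section to the edge, $W(\tilde\sigma^-)$ is a curve transversal to the hypersurface $\mathbf W(\sigma^+)$. They meet at a unique nearby point, and this point lies on a unique leaf $W(\tilde\sigma^+)$. Exchanging the two ends gives the inverse map. The statements on length and dependence follow from the implicit function theorem and the exponential decay in Lemma 5.1.

Differentiate $\Theta_\tau(\dot\gamma_\tau)=0$ in $\tau$ and use $d\Theta_0(\dot\gamma_0,\cdot)=0$. This gives
$$\frac d{dt}\Theta_0(\partial_\tau\gamma_\tau)=-(\partial_\tau\Theta_\tau)(\dot\gamma_0).$$
Integration over $t\in\mathbb R$ yields (4.2). $\square$

Next, let $s$ and $g$ be germs of smooth diffeomorphisms of $\mathbb R\times\mathbb R^D$ that fix $0$ and have the form
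$$s(r,y)=\big(r\kappa(r,y),\,S(r,y)\big),\qquad g(r,y)=\big(r+O(r^2),\,y+O(r)\big). \tag{4.3}$$
Assume that $\theta=\kappa(0)\in(0,1)$ and that all eigenvalues of $L=\partial_yS(0)$ have modulus greater than one. The stable manifold of $s$ is then a smooth curve $y=\varphi(r)$.

On the ring $\mathbb R[[r,y]]$, the operator $g^*-1$ raises the order in $r$. Hence $Y=\log g^*$ is a well defined formal vector field, and it also raises the order in $r$. Its pullback $Y_j=(s^j)^*Y$ is the logarithm of $s^{-j}gs^j$. Let $\mathsf M(t)$ be the $D\times D$ matrix over $\mathbb R[[t]]$ with columns
$$\mathsf m_j(t)=Y_j\big(y-\varphi(r)\big)\big|_{(r,y)=(t,\varphi(t))},\qquad j=0,\dots,D-1. \tag{4.4}$$

**Lemma 4.2.** *Suppose that $\det\mathsf M\neq0$ in $\mathbb R[[t]]$. Then there are $K,C,t_0>0$ with the following property. Every point $(r_0,y_0)$ with*
$$0<r_0<t_0,\qquad|y_0-\varphi(r_0)|<r_0^K \tag{4.5}$$
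*starts an infinite sequence $(r_i,y_i)$ such that each term is the image of the preceding one under $s^{\pm1}$ or $g^{\pm1}$, all $r_i$ are positive, and $\sum_i(r_i+|y_i|)\le Cr_0$.*

*Proof.* Replacing $y$ by $y-\varphi(r)$, we may assume $\varphi=0$. Let $d$ be the order of $\det\mathsf M$, and put $K=2d+1$.

*Step 1: a finite set of words.* The $K$-jets at $0$ of germs $(r+O(r^2),y+O(r))$ form a connected unipotent group. It is therefore a simply connected nilpotent Lie group, and it is normalized by $s$. Let $H$ be its connected subgroup whose Lie algebra is generated by the jets of the $Y_j$, $j\in\mathbb Z$. Let $\Lambda\subset H$ be generated by the jets of the maps $s^{-j}gs^j$. Then $sHs^{-1}=H$.

By Lemma 5.2, $H=\Lambda\mathcal K$ for some relatively compact open neighborhood $\mathcal K$ of the identity in $H$. For $\mu\in\mathbb R^D$, put $h_\mu=\exp\sum_{j=0}^{D-1}\mu_jY_j\in H$. The set
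$$\{s\,h\,h_\mu s^{-1}:\ h\in\mathcal K,\ |\mu|\le1\}$$
is relatively compact in $H$. Hence it is covered by finitely many sets $\psi^{-1}\mathcal K$ with $\psi\in\Lambda$. Represent each of these $\psi$ by a word in $s^{\pm1},g^{\pm1}$. For $h\in H$, let $\hat h$ be the polynomial map of degree at most $K$ with jet $h$.

*Step 2: absorbing a small error.* We claim that, for small $t>0$ and $|y|<t^K$,
$$(t,y)=\hat h_\mu(t',0)\quad\text{for some }|\mu|\le1\text{ and }t'=t+O(t^2). \tag{4.6}$$
The first component of this equation determines $t'$ as a smooth function of $(t,\mu)$. The second then reads $\Psi_t(\mu)=y$. Here $\Psi_t(0)=0$, the second derivatives of $\Psi_t$ are bounded, and $\Psi_t'(0)$ is $\mathsf M(t)$ truncated at degree $K$. Thus $\|\Psi_t'(0)^{-1}\|\le C_1t^{-d}$. For small $t$, the map
$$\mu\mapsto\mu-\Psi_t'(0)^{-1}\big(\Psi_t(\mu)-y\big)$$
is a contraction of the ball $|\mu|\le2C_1t^{d+1}$. This proves (4.6).

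*Step 3: induction.* Say that a point has *level* $t$ if it equals $\hat h(t,y)$ for some $h\in\mathcal K$ and $|y|<t^K$. The initial point has level $r_0$.

Given a point of level $t$, choose $\mu$ and $t'$ by (4.6). Then choose one of the finitely many words $\psi$ so that $\tilde h=\psi s h h_\mu s^{-1}\in\mathcal K$. The maps $\psi\circ s\circ\hat h\circ\hat h_\mu$ and $\hat{\tilde h}\circ s$ have the same $K$-jet, and they range over bounded families in $C^{K+1}$. Therefore
$$\psi\circ s\big(\hat h(t,y)\big)=\hat{\tilde h}(\tilde t,\tilde y),\qquad(\tilde t,\tilde y)=s(t',0)+O(t^{K+1}).$$
The line $y=0$ is invariant under $s$, so $\tilde t=\theta t+O(t^2)$ and $\tilde y=O(t^{K+1})$. If $t_0$ is small, then $|\tilde y|<\tilde t^K$ and $0<\tilde t\le\frac{1+\theta}2t$. So the new point has level $\tilde t$, and we can iterate.

The words have bounded length, so all intermediate points of this step are $O(t)$. The maps $s^{\pm1}$ and $g^{\pm1}$ preserve the sign of $r$. Summing a geometric series completes the proof. $\square$

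### 4.2. A homogeneous model

A polynomial 1-form in $x\in\mathbb R^3$ has *degree* $j$ if its coefficients are homogeneous of degree $j-1$. The coefficients of $\alpha^*$ are even functions, so its Taylor series $\sum\alpha^{(j)}$ contains only odd degrees $j$. For odd $k$, put
$$\alpha=\sum_{j\le k}e^{(k-j)/2}\alpha^{(j)},$$
where $e$ is a new real variable. Let $v=(e,z,w)$ with $w\in\mathbb R^{n-m-2}$. The *model* is the system $A^0$ given by
$$de=\varepsilon\beta,\qquad dz=\alpha+x'\cdot dx'',\qquad dw=0. \tag{4.7}$$
Denote its form by $\Theta^0$, and write $p=(p_e,p_z,p_w)$.

Put $N=k+1$, and fix integers $2\le k_i\le k$. Assign the weights
$$x:\ N,\qquad e:\ 2N,\qquad z:\ kN,\qquad x',x'':\ kN/2,\qquad w_i:\ kk_i. \tag{4.8}$$
Give each component of $p$ the weight $kN$ minus the weight of the corresponding component of $v$. Then $p_z$ has weight zero, and all other weights are positive integers.

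Let $\delta_r$ multiply each variable by $r$ raised to its weight. Then $\delta_r^*\Theta^0=r^{kN}\Theta^0$. Put
$$E=\tfrac1N\,\partial_r\delta_r|_{r=1},\qquad J=\Theta^0(E).$$
For a characteristic $\gamma$ of any form $\Theta$, Cartan's formula gives
$$\frac d{dt}\Theta(E)=(\mathcal L_E\Theta)(\dot\gamma). \tag{4.9}$$
Since $\mathcal L_E\Theta^0=k\Theta^0$, the function $J$ is constant along the characteristics of the model.

**Lemma 4.3.** *There are an odd $k\ge3$ and $\varepsilon\ne0$, independent of $m$ and $n$, for which the following holds. The model has a zero $\sigma_*$, at which $e=p_z=1$ and $x',x'',w,p_w$ vanish, and two chains $\Gamma_s,\Gamma_g$ starting at $\sigma_*$, such that:*

*(a) $\Gamma_s$ ends at $\delta_\theta\sigma_*$ for some $\theta\in(0,1)$.*

*(b) The holonomy of $\Gamma_g$ is the identity near $\sigma_*$.*

*(c) For infinitely many $j$, there is a polynomial 1-form $\omega$ in $x$ of degree $j$ with $\int_{\Gamma_g}\omega=1$.*

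*(d) Near $\sigma_*$, the set $\Sigma$ is a graph over the variables other than $x$. Let $\Pi\subset T_{\sigma_*}\Sigma$ be the coordinate plane of $(z,p_e)$. Then $J(\sigma_*)=0$, and $\Theta^0$ and $dJ$ are independent on $\Pi$.*

*Proof.* For $p_z\ne0$, the form $d\Theta^0$ is nondegenerate on the level sets of $x$, and
$$V_i=\partial_{x_i}+\varepsilon\beta_i\,\partial_e+\alpha_i\,\partial_z-p_z(\partial_e\alpha_i)\,\partial_{p_e}.$$
Thus $x',x'',w,p_w,p_z$ are constant along orbits. Put $P=\varepsilon p_e/p_z$. Up to the constant factor $p_z$, the field $Z$ is given by $\dot z=\alpha(B)$ and
$$\dot x=B,\qquad\dot e=\varepsilon\beta(B),\qquad\dot P=-\varepsilon\,\partial_e\alpha(B), \tag{4.10}$$
where
$$\iota_B(dx_1\wedge dx_2\wedge dx_3)=d_x\alpha+P\,d\beta+\varepsilon\,\beta\wedge\partial_e\alpha.$$
Chains of (4.10) lift to chains of the model.

System (4.10) also makes sense for $\varepsilon=0$, when $e$ and $P$ are parameters. At $\varepsilon=0$, $e=1$, $P=0$, the field $B$ tends to $B^*$ in $C^\infty_{\rm loc}$ as $k\to\infty$. So for large $k$, and for $P$ in a fixed small interval, the hexagon $\Gamma$ continues to a closed chain $\Gamma(P)$ at $\varepsilon=0$, $e=1$. Put
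$$I(P)=\int_{\Gamma(P)}(\alpha+P\beta).$$
The chain $\Gamma(P)$ is tangent to the kernel of $d_x(\alpha+P\beta)$, so Stokes' formula gives $I'(P)=\int_{\Gamma(P)}\beta$. By (3.1), for large $k$ the function $I$ has a zero $P_0$ close to $0$, with $I'(P_0)>0$. Fix such a $k$.

For small $\varepsilon$, the holonomy of the continued hexagon sends $(e,P)=(1,P)$ to
$$e_1=1+\varepsilon\int_{\Gamma(P)}\beta+O(\varepsilon^2),\qquad P_1=P-\varepsilon\int_{\Gamma(P)}\partial_e\alpha+O(\varepsilon^2).$$
At $e=1$, Euler's identity reads
$$2\partial_e\alpha+(k-2)P\beta=k(\alpha+P\beta)-\mathcal L_{x\cdot\partial_x}(\alpha+P\beta).$$
By Cartan's formula, the last term has zero integral over $\Gamma(P)$. Hence the smooth function
$$\varepsilon^{-1}\big(P_1-Pe_1^{(k-2)/2}\big)$$
equals $-\frac k2I(P)$ at $\varepsilon=0$. By the implicit function theorem, it vanishes at some $P_*(\varepsilon)$ tending to $P_0$ as $\varepsilon\to0$.

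Take $\varepsilon<0$ small, and define $\theta\in(0,1)$ by $\theta^{2N}=e_1$. Then $P_1=\theta^{(k-2)N}P_*$. Let $\Gamma_s$ be this chain, started at the value $z_*$ that solves
$$z_*+\int_{\Gamma_s}\alpha=\theta^{kN}z_*.$$
This defines $\sigma_*$. Near $x=o$, the zeros form a graph over the other variables, because $\partial_xB$ is invertible. The dilations preserve $\Sigma$, and $\theta$ is close to $1$. This proves (a).

The rotation $R$, acting on $x$ alone, preserves $Z$. It fixes each zero near $\sigma_*$ and near $\delta_\theta\sigma_*$, by the graph property. Hence $\Gamma_s$ and $R\Gamma_s$ have the same holonomy. Let $\Gamma_g$ be $\Gamma_s$ followed by the reverse of $R\Gamma_s$. Then (b) holds.

For large $k$ and small $\varepsilon$, the $x$-projection of $\Gamma_g$ avoids $0$. It passes near $(\pi,\pi/2,0)$ exactly once, with $\dot x_2>0$. So some continuous 1-form has nonzero integral over it. If (c) failed, there would be $j_0$ such that $\int_{\Gamma_g}|x|^{2j_0}\omega=0$ for all polynomial 1-forms $\omega$. This contradicts Weierstrass' approximation theorem.

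Finally, $J(\sigma_*)=J(\delta_\theta\sigma_*)=\theta^{kN}J(\sigma_*)$, so $J(\sigma_*)=0$. On the surface in $\Sigma$ through $\sigma_*$ parametrized by $(z,P)$, we have
$$\Theta^0=dz-(\alpha+P\beta)(\partial_Px)\,dP,\qquad J=kz+\frac{2P}{\varepsilon}-(\alpha+P\beta)(x\cdot\partial_x).$$
Thus $dJ-k\Theta^0=(2/\varepsilon+O(1))\,dP$ as $\varepsilon\to0$. This gives (d) for small $\varepsilon$. $\square$

### 4.3. Return maps of a general system

Fix $k$ and $\varepsilon$ as in Lemma 4.3, and let $n\ge n_0=1+\dim\mathfrak f$. We use the notation of Section 5.3: $\zeta=(\zeta_I)$ are exponential coordinates on the group of $\mathfrak f$, and $F_1,\dots,F_m$ are its left invariant generators.

Call $f$ *free at $q_0$* if the brackets $f_I(q_0)$ corresponding to a basis of $\mathfrak f$ are independent. This is an open condition. It is also dense, since it asks for the nonvanishing of one of finitely many polynomials in the jet of $f$, and the $F_i$ satisfy it.

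In coordinates $(\zeta,c)\in\mathbb R^{\dim\mathfrak f}\times\mathbb R^{n-\dim\mathfrak f}$, give $\zeta_I$ the degree $|I|$. Let $\mathcal I$ be the ideal of smooth functions generated by the monomials in $\zeta$ of degree at least $k$. Put $\xi=(\zeta_1,\dots,\zeta_m)$. A chart centered at $q_0$ is *adapted* if the span of $f$ has a frame $X_1,\dots,X_m$ such that $X_i\xi_j=\delta_{ij}$ and all coefficients of $X_i-F_i$ lie in $\mathcal I$.

**Lemma 4.4.** *(i) A system that is free at $q_0$ has an adapted chart. If a chart is adapted to $f$, then every system close to $f$ has an adapted chart close to it.*

*(ii) After a fixed polynomial change of coordinates, a system in an adapted chart takes the form $dv=A\,d\xi$ with $v=(e,z,w)$, and the forms*
$$\Theta^r=r^{-kN}\delta_r^*\Theta$$
*extend smoothly to $r=0$ on compact sets, with value $\Theta^0$. The extension depends continuously on $A$.*

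*Proof.* (i) Choose functions $\xi$ vanishing at $q_0$ and a frame with $X_i\xi_j=\delta_{ij}$. Brackets of length at least two annihilate $\xi$. Choose a submanifold $c\mapsto q(c)$ of $\{\xi=0\}$ through $q_0$, complementary to the span of the $X_I(q_0)$. By Lemma 5.3, the inverse of the map $\Phi_X$ defined there is an adapted chart.

Now start from any adapted chart, and take $q(c)=(0,c)$. The coefficients of $X_I-F_I$ are $O(\|\zeta\|^{k+1-|I|})$. By Gronwall's inequality, $\Phi_X=\mathrm{id}+O(\|\zeta\|^{k+1})$, so $\Phi_X$ preserves $\mathcal I$. Let $X'$ be the frame of a nearby system, with $X'_i\xi_j=\delta_{ij}$. The map $\Phi_X\circ\Phi_{X'}^{-1}$ is close to the identity and preserves $\xi$. By Lemma 5.3 it carries $X_i'$ to $X_i$ modulo $\mathcal I$. Hence it is an adapted chart for the nearby system.

(ii) The generators $\hat X_i$ of (4.7) span a Lie algebra that is nilpotent of step at most $k$. So the polynomial map $\zeta\mapsto\exp(\sum\zeta_I\hat X_I)(0)$ carries $F_i$ to $\hat X_i$. Its nonzero components are $\xi$, the function $e(\zeta)=\varepsilon(\zeta_{12}+x_1x_2/2)$, and a polynomial $z(\zeta)$.

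Replace $\zeta_{12}$ by $e=e(\zeta)$, and replace $c_1$ by $z=c_1+z(\zeta)$. Call the remaining coordinates, other than $\xi$, the $w_i$. Put $k_i=|I|$ if $w_i=\zeta_I$, and $k_i=k$ if $w_i$ is a component of $c$. Modulo $\mathcal I$, the equations for $e$ and $z$ are those of (4.7). Also modulo $\mathcal I$, the coefficients in the equation for $w_i$ are homogeneous polynomials in $\zeta$ of degree $k_i-1$.

By (4.8), $\zeta_I\circ\delta_r$ is divisible by $r^{k|I|}$, and $\delta_r^*d\xi_j$ is divisible by $r^N$. After rescaling, the terms from $\mathcal I$ therefore carry at least the factor $r^{k^2+N-kN}=r$. The polynomial terms in the equation for $w_i$ carry at least the factor $r^{k(k_i-1)+N-kk_i}=r$. Taylor's formula gives the asserted smoothness and continuity. $\square$

We now define the return maps. Let $\Sigma_r$ be the zero set (4.1) for $\Theta^r$. Since $\delta_\kappa^*\Theta^r=\kappa^{kN}\Theta^{\kappa r}$, the map $\delta_\kappa^{-1}$ carries $\Sigma_r$ to $\Sigma_{\kappa r}$.

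Let $y\in\mathbb R^D$ be the deviation of $(z,p_e,x',x'',w,p_w)$ from its value at $\sigma_*$. By Lemma 4.3(d), for small $(r,y)$ there is a unique point $\sigma(r,y)\in\Sigma_r$ near $\sigma_*$ with these coordinates and with $e=p_z=1$.

Follow the continuation of $\Gamma_s$ for $\Theta^r$, starting at $\sigma(r,y)$. At its final point, put $\kappa=e^{1/(2N)}$, apply $\delta_\kappa^{-1}$, and divide $p$ by $p_z$. The result has the form $\sigma(\kappa r,y')$. Define
$$s(r,y)=(\kappa r,y').$$
Define $g$ in the same way from $\Gamma_g$. Both maps are smooth by Lemma 4.1.

For $r>0$, put $\lambda(r,y)=\delta_r\sigma(r,y)$. This is a zero for the original form $\Theta$. The rescaled chains have bounded length, and all components of $q$ have positive weight. We obtain:

**(J)** If $r>0$ and $(r',y')$ is the image of $(r,y)$ under $s^{\pm1}$ or $g^{\pm1}$, then a characteristic of $\Theta$ joins $\lambda(r,y)$ to a multiple of $\lambda(r',y')$. Its projection to $M$ has length $O(r)$.

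**Lemma 4.5.** *The maps $s$ and $g$ have the form (4.3), with $\kappa(0)=\theta$. The matrix $L$ equals $\theta^{-kN}\mathrm{Id}$ on $\Pi$. It multiplies each remaining coordinate vector by $\theta^{-j}$, where $j>0$ is the weight of that coordinate.*

*Proof.* The first assertion follows from Lemma 4.3(a) and (b). At $r=0$, the holonomy fixes $x',x'',w,p_w$, and its action on $(e,z,p_e)$ does not depend on them. This gives the last assertion and shows that $\Pi$ is invariant.

The holonomy preserves $\Theta^0|_\Sigma$ and $J$, and $\delta_\theta^{-1}$ multiplies both by $\theta^{-kN}$. The variation of $\kappa$ contributes a multiple of $E$, and at $\sigma_*$ we have
$$\Theta^0(E)=J=0,\qquad dJ(E)=kJ=0. \tag{4.11}$$
Hence $\Theta^0\circ L=\theta^{-kN}\Theta^0$ and $dJ\circ L=\theta^{-kN}dJ$ on $\Pi$. Lemma 4.3(d) finishes the proof. $\square$

Call $A$ *nondegenerate* if its matrix (4.4) satisfies $\det\mathsf M\ne0$. Each Taylor coefficient of $\mathsf M$ depends continuously on $A$, so this condition is open.

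**Lemma 4.6.** *Every $A$ as in Lemma 4.4 can be made nondegenerate by an arbitrarily small polynomial perturbation with coefficients in $\mathcal I$.*

*Proof. Step 1: perturbations of the model.* Take $\omega$ of degree $j>k$ as in Lemma 4.3(c). We perturb (4.7) to $A^0+\tau\Xi$ in three ways. In each case, let $\mathbf b\in\mathbb R^D$ be the derivative at $\tau=0$ of the normalized final point of $\Gamma_g$, when the initial point has $y=0$.

1. Replace $dw_i=0$ by $dw_i=\tau\omega$. On the invariant set $p_w=0$, all other equations of the characteristics are unchanged. Hence $\mathbf b=\partial_{w_i}$.

2. Add $\tau w_i\omega$, $\tau x_i'\omega$ or $\tau x_i''\omega$ to the right side of the equation for $dz$. The set where the factor $w_i$, $x_i'$ or $x_i''$ vanishes is invariant. On it, with $p_z=1$, the only change is $dp_{w_i}=-\tau\omega$, $dx_i''=-\tau\omega$ or $dx_i'=\tau\omega$, respectively. Hence $\mathbf b=-\partial_{p_{w_i}}$, $-\partial_{x_i''}$ or $\partial_{x_i'}$.

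3. Add $\tau\omega$ to the right side of the equation for $dz$. Then $x',x'',w,p_w$ stay zero, so $\mathbf b\in\Pi$. We have $\Theta_\tau=\Theta^0-\tau p_z\omega$ and $\mathcal L_E\Theta_\tau=k\Theta_\tau-(j-k)\tau p_z\omega$. The chain is closed at $\tau=0$, so (4.2), (4.9) and (4.11) give
$$\Theta^0(\mathbf b)=1,\qquad dJ(\mathbf b)=-(j-k).$$
By Lemma 4.3(d), two different degrees $j$ give a basis of $\Pi$.

All these vectors $\mathbf b$ are eigenvectors of $L$. They span $\mathbb R^D$ even if $j$ is required to exceed a given bound.

Each $\Xi$ is homogeneous for the weights (4.8). So replacing $A$ by $A+\tau\Xi$ changes the rescaled system by $\tau r^Q\Xi$, where the integer $Q$ tends to infinity with $j$.

*Step 2: the variation of $\mathsf M$.* Consider $A+\tau\Xi$, and let a dot denote $\partial_\tau|_{\tau=0}$. The holonomies are smooth functions of $(r,y,\tau r^Q)$. Hence $\dot s$ and $\dot g$ have the form $(O(r^{Q+1}),O(r^Q))$, and the $y$-component of $\dot g$ is $r^Q(\mathbf b+O(|r|+|y|))$.

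It follows that the variations of the operators $s^*$ and $g^*$ raise the order in $r$ by at least $Q$. Recall that $g^*-1$ and $Y$ raise it by at least one. Modulo operators that raise it by at least $Q+1$, the variation of $Y$ is therefore the variation of $g^*$, and $\dot Y_i=(s^i)^*\dot Y$.

The Taylor coefficient $\varphi_i$ of $\varphi$ is determined by an equation for $(L-\theta^i)\varphi_i$, whose right side involves only earlier coefficients and the $i$-jet of $s$. Thus $\dot\varphi=O(t^Q)$. Since $Y_i$ raises the order in $r$, the variation of $\varphi$ contributes only $O(t^{Q+1})$ to (4.4). Finally, $r\circ s^i=\theta^it+O(t^2)$ on the stable curve. We conclude that
$$\dot{\mathsf m}_i(t)=t^Q\,\theta^{iQ}L^{-i}\mathbf b+O(t^{Q+1}). \tag{4.12}$$

*Step 3: maximal rank.* Fix an open neighborhood of $A$. Among the allowed perturbations in it, choose one for which the rank $\rho$ of $\mathsf M$ over $\mathbb R((t))$ is maximal, and call it $A$ again.

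Suppose that $\rho<D$. Choose a row $\nu(t)$ and a column $\eta(t)$ over $\mathbb R[[t]]$ with
$$\nu\mathsf M=0,\qquad\mathsf M\eta=0,\qquad\nu(0)\ne0,\qquad\eta(0)\ne0.$$
For small $\tau$, the matrix of $A+\tau\Xi$ has rank at most $\rho$. This forces $\nu\dot{\mathsf M}\eta=0$. Indeed, bring $\mathsf M$ to diagonal form by row and column operations independent of $\tau$, and differentiate the minors of size $\rho+1$.

Let $L\mathbf b=\ell\,\mathbf b$, and put $\chi(X)=\sum_i\eta_i(0)X^i$. By (4.12), the coefficient of $t^Q$ in $\nu\dot{\mathsf M}\eta$ is
$$\chi(\theta^Q/\ell)\;\nu(0)\mathbf b.$$
The polynomial $\chi$ is nonzero, and $\ell$ takes finitely many values. So $\chi(\theta^Q/\ell)\ne0$ for all large $Q$. Hence $\nu(0)$ annihilates all vectors $\mathbf b$ of Step 1 with $j$ large. They span $\mathbb R^D$, which contradicts $\nu(0)\ne0$. $\square$

### 4.4. Proofs of Theorems 2.1 and 2.2

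*Proof of Theorem 2.1.* Let $\mathcal O(q_0)$ be the set of systems that are free at $q_0$ and nondegenerate in some adapted chart. By Lemma 4.4, it is open in the compact-open topology. By Lemmas 4.4 and 4.6, with the perturbations cut off away from $q_0$, it is dense in the Whitney topology. So it is open and dense in both.

Let $f\in\mathcal O(q_0)$. Let $\Omega$ be the open set (4.5), and let $O\subset M$ be the projection of $\lambda(\Omega)$.

*Step 1: $O$ is open.* Near $\lambda(r,y)$, the set $\Sigma$ is a graph over the variables other than $x$. These variables are parametrized by $r$ (through $e=r^{2N}$), by $y$, and by the scale of $p$. So the positive multiples of the points of $\lambda(\Omega)$ form an open subset of $\Sigma$.

By (4.1), the entries of $B$ are, up to sign, those of the Schur complement of the $(x',x'')$-block in the skew matrix $\big(\lambda([X_i,X_j])\big)$. Near $q_0$, the fields $X_i$ and $[X_i,X_j]$, $i<j$, are independent. Hence, by varying $p$ with $q$ fixed, we can vary the $x$-block of this matrix arbitrarily and keep the other entries fixed. Thus $\partial_pB$ is onto. The projection $\Sigma\to M$ is therefore a submersion, and $O$ is open.

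*Step 2: every point of $O$ is joined to $q_0$.* Let $(r_0,y_0)\in\Omega$, and take the sequence $(r_i,y_i)$ of Lemma 4.2. Concatenate the characteristics given by (J), multiplying each by a constant so that their endpoints match. The projection of the resulting curve has length $O(t_0)$ and converges to $q_0$.

Parametrize it by the arclength of $\xi$. Then $p$ solves a linear equation with bounded coefficients on a bounded interval. So it is Lipschitz and has a nonzero limit. The weights of $p_e$ and $p_w$ are positive, so $p_e/p_z$ and $p_w/p_z$ tend to zero along the points $\lambda(r_i,y_i)$. After multiplication by a constant, the characteristic therefore ends at the covector $dz|_{q_0}$.

*Step 3: conclusion.* This final covector is the same for all initial points. So any one of these characteristics can be followed by the reverse of any other. Hence any two points of $O\cup\{q_0\}$ are joined by an abnormal trajectory of length $O(t_0)$ through $q_0$. Reparametrize it linearly on $[0,T]$. If $t_0$ is small enough, it stays in $M'$ and its control satisfies $\|u\|_\infty\le\delta$. $\square$

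*Proof of Theorem 2.2.* Let $\{q_j\}$ be a dense sequence in $M$, and let $f\in\bigcap_j\mathcal O(q_j)$. Let $M_\delta$ be the union of all open sets in which any two points are joined by an abnormal trajectory in $M$ with $\|u\|_\infty\le\delta$. This set is open, and $\mathrm{Abn}_\delta(q)$ is a neighborhood of $q$ for each $q\in M_\delta$. By Theorem 2.1, its closure contains every $q_j$. $\square$

## 5. Appendix

### 5.1. Manifolds of equilibria

We use the stable manifold theorem in the following form (see [9]).

**Lemma 5.1.** *Let a smooth vector field vanish on a submanifold $\Sigma$, and suppose that its eigenvalues normal to $\Sigma$ have nonzero real parts. Then, locally, the stable manifolds of the points $\sigma\in\Sigma$ are the fibers of a smooth manifold fibered over $\Sigma$. Their orbits have the form $\sigma+\eta(t)$, where $\eta$ and each of its derivatives with respect to time, initial data and parameters decay exponentially, locally uniformly. These objects depend smoothly on parameters, and continuously on the field and on $\Sigma$ in the $C^\infty$ topology. The same holds for unstable manifolds.*

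### 5.2. Nilpotent groups

The next fact is classical and goes back to Malcev.

**Lemma 5.2.** *Let $H$ be a simply connected nilpotent Lie group whose Lie algebra is generated by elements $Y_j$. Let $\Lambda$ be the subgroup generated by the $\exp Y_j$. Then $H=\Lambda\mathcal K$ for some compact set $\mathcal K$.*

*Proof.* The last nonzero term $\mathfrak c$ of the lower central series is central, and it is spanned by iterated brackets of the $Y_j$ of maximal length. The exponentials of these brackets are the corresponding group commutators. So $\Lambda$ contains a lattice of $\exp\mathfrak c$. Induction on the step, applied to $H/\exp\mathfrak c$, completes the proof. $\square$

### 5.3. Exponential coordinates

Let $\mathfrak f$ be the free nilpotent Lie algebra of step $k$ with $m$ generators. Choose a basis of iterated brackets $F_I$ that contains the generators $F_1,\dots,F_m$ and $F_{12}=[F_1,F_2]$. Write $|I|$ for the length of $F_I$. We regard the $F_I$ as left invariant fields in the exponential coordinates $\zeta=(\zeta_I)$, and put $\|\zeta\|=\max_I|\zeta_I|^{1/|I|}$.

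For vector fields $X_1,\dots,X_m$, with corresponding brackets $X_I$, and a smooth map $c\mapsto q(c)$, set
$$\Phi_X(\zeta,c)=\exp\Big(\sum_I\zeta_IX_I\Big)\big(q(c)\big).$$
The following is a form of the approximation theorem of Rothschild and Stein [17].

**Lemma 5.3.** *Locally uniformly in $c$, one has $X_i\circ\Phi_X-D\Phi_X\,F_i=O(\|\zeta\|^k)$. By Taylor's formula, the components of this difference lie in $\mathcal I$.*

*Proof.* By the Campbell–Hausdorff formula,
$$\exp(tX_i)\big(\Phi_X(\zeta,c)\big)-\Phi_X\big(\zeta\cdot\exp(tF_i),c\big)=O\big((\|\zeta\|+|t|)^{k+1}\big).$$
The left side is smooth. So its Taylor expansion in $(\zeta,t)$ contains only monomials of degree greater than $k$, where $\zeta_I$ has degree $|I|$ and $t$ has degree one. Differentiate at $t=0$. $\square$

## References

[1] A. A. Agrachev, Some open problems, in *Geometric Control Theory and Sub-Riemannian Geometry*, Springer INdAM Ser. 5 (2014), 1–13.

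[2] A. A. Agrachev and A. V. Sarychev, Abnormal sub-Riemannian geodesics: Morse index and rigidity, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 13 (1996).

[3] A. Belotto da Silva, A. Figalli, A. Parusiński and L. Rifford, Strong Sard conjecture and regularity of singular minimizing geodesics for analytic sub-Riemannian structures in dimension 3, *Invent. Math.* 229 (2022).

[4] A. Belotto da Silva, A. Parusiński and L. Rifford, Abnormal singular foliations and the Sard conjecture for generic co-rank one distributions, available on arXiv.

[5] C. Bonatti and L. J. Díaz, Persistent nonhyperbolic transitive diffeomorphisms, *Ann. of Math.* 143 (1996).

[6] Y. Chitour, F. Jean and E. Trélat, Genericity results for singular curves, *J. Differential Geom.* 73 (2006).

[7] A. Delshams, R. de la Llave and T. M. Seara, Geometric properties of the scattering map of a normally hyperbolic invariant manifold, *Adv. Math.* 217 (2008).

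[8] L. Deng and X. Zhang, Second order necessary conditions for endpoints-constrained optimal control problems on Riemannian manifolds, arXiv preprint, July 2020.

[9] N. Fenichel, Geometric singular perturbation theory for ordinary differential equations, *J. Differential Equations* 31 (1979).

[10] L. Hsu, Calculus of variations via the Griffiths formalism, *J. Differential Geom.* 36 (1992).

[11] I. Kupka, Counterexample to the Morse–Sard theorem in the case of infinite-dimensional manifolds, *Proc. Amer. Math. Soc.* 16 (1965).

[12] Y.-T. Lau and J. M. Finn, Three-dimensional kinematic reconnection in the presence of field nulls and closed field lines, *Astrophys. J.* 350 (1990).

[13] E. Le Donne, A. Lerario, L. Nalon, N. Paddeu and L. Rizzi, Sard property for rank 2 polarizations in metabelian Lie groups, arXiv:2607.12530.

[14] E. Le Donne, R. Montgomery, A. Ottazzi, P. Pansu and D. Vittone, Sard property for the endpoint map on some Carnot groups, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 33 (2016).

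[15] A. Lerario, L. Rizzi and D. Tiberio, A sub-Riemannian endpoint map with no regular values, arXiv:2609.05991.

[16] R. Montgomery, *A Tour of Subriemannian Geometries, Their Geodesics and Applications*, Amer. Math. Soc., 2002.

[17] L. P. Rothschild and E. M. Stein, Hypoelliptic differential operators and nilpotent groups, *Acta Math.* 137 (1976).

[18] J. E. Spingarn and R. T. Rockafellar, The generic nature of optimality conditions in nonlinear programming, *Math. Oper. Res.* 4 (1979).

[19] B. Wang and I. Zelenko, An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps, arXiv:2610.24080.

[20] I. Zelenko and M. Zhitomirskii, Rigid paths of generic 2-distributions on 3-manifolds, *Duke Math. J.* 79 (1995).
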